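\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{An Obstacle Problem for Elastic Hypersurfaces:\\ Optimal Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal regularity in the obstacle problem for the bending energy of $n$-dimensional graphs and in its linear model, the biharmonic obstacle problem. Solutions of class $C^1\cap W^{2,2}$ have bounded curvature, and we characterize the points at which the curvature is discontinuous. For $n=2$ there are no such points, so solutions of the Willmore obstacle problem are $C^2$. For every $n\ge3$ they occur in both problems, even when the obstacle is a hyperplane. In particular, the $C^2$ theorem of Caffarelli and Friedman does not extend beyond the plane.
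\end{abstract}

\section{Introduction}
\subsection{Model and main results}

Let $\Omega\subset\R^n$ be open. The bending energy of the graph of $u:\Omega\to\R$ is
\[
\mathcal W(u)=\int_\Omega H^2\sqrt{1+|Du|^2}\,dx,\qquad H=\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}} .
\]
This is the Euler--Bernoulli energy for $n=1$ and, up to a factor, the Willmore energy for $n=2$. Its approximation for small slopes is the plate energy
\[
\mathcal P(u)=\int_\Omega(\Delta u)^2\,dx .
\]
We study both under the constraint $u\ge\psi$. With the notation $A:B=\operatorname{tr}(AB)$, they are of the form
\[
\mathcal E(u)=\int_\Omega \big(a(Du):D^2u\big)^2+b(Du)\,dx .
\]
Here $b=0$, and $a=I$ for $\mathcal P$, while for $\mathcal W$
\begin{equation}\label{eq:a}
a(p)=(1+|p|^2)^{-\frac14}\Big(I-\frac{p\otimes p}{1+|p|^2}\Big).
\end{equation}
The term $b$ allows us to add a multiple of the area.

\begin{ass}\label{ass}(Assumptions on the data)

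Throughout, $n\ge2$ and $\psi\in C^2(\Omega)$. The functions $a$ and $b$ are smooth on $\R^n$, and each $a(p)$ is a symmetric positive definite matrix.
\end{ass}

Half of the first variation of $\mathcal E$ at $u$ is
\[
\Lambda_u(\phi)=\int_\Omega (A:D^2u)(A:D^2\phi)+F\cdot D\phi\,dx ,
\]
where $A=a(Du)$ and $F_i=(A:D^2u)(\partial_ia(Du):D^2u)+\frac12\partial_ib(Du)$.

\begin{definition}\label{def:sol}(Solutions)

A function $u\in C^1(\Omega)\cap W^{2,2}_{loc}(\Omega)$ is a \emph{solution} if $u\ge\psi$ and $\Lambda_u(\phi)\ge0$ for all $\phi\in C_c^\infty(\Omega)$ with $u+\phi\ge\psi$. By the Riesz theorem and mollification, the second condition means that there is a Radon measure $\mu\ge0$, the \emph{contact force}, such that
\begin{equation}\label{eq:EL}
\spt\mu\subset\{u=\psi\},\qquad \Lambda_u(\phi)=\int\phi\,d\mu\quad\text{for all }\phi\in C^1_c(\Omega)\cap W^{2,2}(\Omega).
\end{equation}
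\end{definition}

For curves the problem is well understood. Dall'Acqua and Deckelnick \cite{DD} proved that minimizers exist for small obstacles, and that they are $C^2$ with $u'''\in BV$. M\"uller \cite{Mueller} showed that large cone obstacles admit no minimizing graph, and obtained minimizers for obstacles of any size by allowing vertical segments. Miura \cite{Miura} and Yoshizawa \cite{Yoshizawa} completed the picture for cones among symmetric graphs. Grunau and Okabe \cite{GO} treated clamped ends, and also surfaces of revolution with positive profile. In all these works the Euler--Lagrange equation is an ordinary differential equation, and the continuity of the curvature comes from integrating it. We ask whether the curvature remains continuous in higher dimensions.

For the plate energy, Frehse \cite{Frehse} proved that $W^{2,2}$-minimizers are $C^{1,1}_{loc}$ in every dimension. In particular they are solutions in the above sense. Caffarelli and Friedman \cite{CF} proved in 1979 that they are $C^2$ if $n=2$. To our knowledge, the continuity of $D^2u$ for $n\ge3$ has been undecided since then; see \cite{DH} for a survey of the subject. Aleksanyan \cite{Aleksanyan}, who studies $\psi=0$, lists the optimal regularity as an open problem and exhibits a solution that is exactly $C^{2,1/2}$. Discontinuous second derivatives were known for a plate caught between \emph{two} obstacles \cite{CFT}.

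Less was known for the nonlinear energy. Pozzetta \cite{Pozzetta} constructed closed surfaces of class $C^{1,\alpha}\cap W^{2,2}$ that minimize a Willmore type energy in a container, and raised the question whether they are $C^2$.

Our first result describes the second derivatives of an arbitrary solution.

\begin{theorem}\label{thm:reg}(Regularity and the discontinuity set)

Let $u$ be a solution with contact force $\mu$.
\begin{enumerate}
\item We have $u\in C^{1,1}_{loc}(\Omega)$, and $Du$ is differentiable at every point of $\Omega$.
\item For $x_0\in\Omega$ the following are equivalent:
\begin{enumerate}
\item $D^2u$ is discontinuous at $x_0$;
\item $a(Du):D^2u$ is discontinuous at $x_0$;
\item $x_0\in\spt\mu$ and $\rank D^2(u-\psi)(x_0)\ge2$.
\end{enumerate}
\item The set $\Sigma$ of these points is covered by countably many Lipschitz graphs of dimension $n-2$, and $\mu(\Sigma)=0$.
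\item If $n=2$, then $\Sigma$ is empty and $u\in C^2(\Omega)$.
\end{enumerate}
\end{theorem}

For $\mathcal W$, condition (b) says that the mean curvature is discontinuous. The last assertion answers Pozzetta's question.

\begin{cor}\label{cor:conf}(Confined Willmore surfaces)

Let $O\subset\R^3$ be open and bounded with $C^2$ boundary, and let $\kappa\in\R$. Suppose that $S\subset\overline O$ is a closed embedded surface of class $C^1\cap W^{2,2}$ whose energy $\int_S(H^2-\kappa)\,d\mathcal H^2$ equals the infimum over all smooth closed surfaces in $\overline O$. Then $S$ is of class $C^2$.
\end{cor}

Such surfaces exist for all small $\kappa>0$ by \cite[Theorem A]{Pozzetta}. Our main result shows that the continuity of the curvature stops at dimension two, even for the simplest obstacle.

\begin{theorem}\label{thm:main}(Discontinuous curvature above a flat obstacle)

Let $n\ge3$, $\psi\equiv0$ and $\mathcal E\in\{\mathcal P,\mathcal W\}$. Then there is a solution $u$ in a ball $B\subset\R^n$ with $\Sigma\ne\emptyset$. Thus $\Delta u$, respectively $H$, is discontinuous, and $u\notin C^2(B)$.

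If $n=3$, one can also arrange that $\{u=0\}$ is a compact subset of $B$ and that
\begin{equation}\label{eq:strict}
\mathcal E(u+\phi)\ge\mathcal E(u)+\tfrac14\|\Delta\phi\|_{L^2}^2
\end{equation}
for all $\phi\in W^{2,2}_0(B)$ with $u+\phi\ge0$ and $\|D\phi\|_\infty\le c_0$. Here $c_0=\infty$ for $\mathcal P$, and $c_0>0$ is an absolute constant for $\mathcal W$.
\end{theorem}

The remaining assertions of Theorem \ref{thm:reg} cannot be improved either.

\begin{theorem}\label{thm:sharp}(Sharpness)
\begin{enumerate}
\item Let $n\ge3$ and $\mathcal E=\mathcal P$. There are $\psi\in C^\infty(\R^n)$ and a solution with $\mathcal H^{n-2}(\Sigma)>0$.
\item Let $n=2$, $\mathcal E=\mathcal W$, and let $\omega$ be any modulus of continuity. There are $\psi\in C^\infty(B_1)$ and a solution for which $|H(x)-H(0)|/\omega(|x|)$ is unbounded near $0$. The same holds for $\mathcal P$ with $\Delta u$ in place of $H$.
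\end{enumerate}
\end{theorem}

For smooth obstacles the optimal regularity is therefore $C^2$ if $n=2$ and $C^{1,1}$ if $n\ge3$, for both energies.

The proof of Theorem \ref{thm:reg} starts with a Morrey estimate, obtained by a blow-up argument in Section \ref{sec:morrey}. It allows us to write $D^2u$ as a potential of $\mu$ plus a continuous function. The use of potential theory to bound $D^2u$, and to prove its continuity in the plane, is due to \cite{Frehse,CF}. Section \ref{sec:sigma} develops it into the rank criterion.

The idea behind Theorem \ref{thm:main} is as follows. In $\R^3$, the graph of $x_1^2+x_2^2$ rests on the obstacle along the $x_3$-axis, and we press it down slightly. A line cannot carry any force, so the contact set thickens into very thin tubes. The force per unit length approximately solves a one-dimensional obstacle problem of second order. We vary the boundary data until two tubes merge. At that moment we find a point of $\spt\mu$ at which the force is so weak that the Hessian still has rank at least two. The picture is that of Lebesgue's spine in potential theory. The argument, given in Section \ref{sec:counter}, is stable under small $C^{2,1/2}$ perturbations, and this is what carries it from $\mathcal P$ to $\mathcal W$. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

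\section{Preliminaries}\label{sec:prelim}

The facts collected here are essentially contained in \cite{Frehse,CF,Landkof}. We prove them in the appendix in the form that we need. In this section $A$ ranges over a compact set of symmetric positive definite matrices, and constants depend only on this set and on $n$.

We write $\varrho_s=s^{-n}\varrho(\cdot/s)$. Put $k(z)=|z|^{2-n}$ if $n\ge3$ and $k(z)=\log\frac1{|z|}$ if $n=2$, with $k(0)=\infty$. Let $\Phi$ be the standard fundamental solution of $\Delta^2$. Then $\Phi_A(z)=(\det A)^{-1/2}\Phi(A^{-1/2}z)$ is a fundamental solution of $(A:D^2)^2$.

\begin{lemma}\label{lem:kernel}(The Hessian of the fundamental solution)

There is $r_*\in(0,\frac14)$ such that for $0<|z|\le r_*$
\begin{equation}\label{eq:kbound}
|D^2\Phi_A(z)|\le Ck(z),\qquad |D^{2+m}\Phi_A(z)|\le C_m|z|^{2-n-m}\quad(m\ge1),
\end{equation}
and, with some $c>0$,
\begin{equation}\label{eq:ksign}
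M:D^2\Phi_A(z)\le-c\,k(z)\qquad\text{if }M=A\ \text{ or }\ M=A-\frac{A\xi\otimes A\xi}{A\xi\cdot\xi},\quad\xi\ne0 .
\end{equation}
The second matrix $M$ is positive semidefinite, and $M\xi=0$. For fixed $\varrho\in C_c^\infty(\R^n)$, the bounds \eqref{eq:kbound} also hold for $\varrho_s*\Phi_A$, uniformly for small $s$.
\end{lemma}

\begin{lemma}\label{lem:nearest}(Weak maximum principle)

Let $\nu\ge0$ be a nonzero finite measure supported in a closed ball of radius $r_*/2$. If $x$ lies in this ball and $\bar x$ is a point of $\spt\nu$ nearest to $x$, then $(k*\nu)(x)\le2^n(k*\nu)(\bar x)$.
\end{lemma}

\begin{lemma}\label{lem:zero}(The Laplacian at a zero)

Let $\varrho$ be the standard mollifier, and define $0\le\tilde\varrho\in C_c^\infty(\R^n)$ by $D\varrho(z)=-\tilde\varrho(z)z$. If $V\ge0$ is of class $W^{2,2}$ near $x$ and $\liminf_{s\to0}(\tilde\varrho_s*V)(x)=0$, then $\limsup_{s\to0}(\varrho_s*\Delta V)(x)\ge0$.
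\end{lemma}

\begin{prop}\label{prop:linear}(Frehse's estimate for constant coefficients)

Let $L=A:D^2$, and let $V\in W^{2,2}(B_1)$ satisfy $L^2V\ge0$. Assume that either $L^2V=0$, or that $V\ge0$ and $\int LV\,L(\eta^2V)\,dx=0$ for all $\eta\in C_c^\infty(B_1)$. Then, for some constants $c_1,C>0$,
\[
\|D^2V\|_{L^\infty(B_{c_1})}\le C\|D^2V\|_{L^2(B_1)} .
\]
\end{prop}

We also use $\|D^2\phi\|_{L^2}\le C\|A:D^2\phi\|_{L^2}$ for compactly supported $\phi\in W^{2,2}$, which follows by Fourier transformation.

\section{A Morrey Estimate}\label{sec:morrey}

In this section and the next, $u$ is a solution and $v=u-\psi\ge0$. We fix $\Omega'\Subset\Omega$ and consider small balls with centers in $\Omega'$. Constants may depend on $u$, on $\Omega'$ and on the data. Note that $|F|\le C(1+|D^2v|^2)$ on such balls. Let $\omega(r)$ be a common bound for the oscillations of $Dv$ and $A$ on the balls $B_{2r}(x)$, with $\omega(r)\to0$ as $r\to0$. We set
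\[
e(x,r)=\frac1{|B_r|}\int_{B_r(x)}|D^2v|^2\,dy .
\]

\begin{lemma}\label{lem:cacc}(Smallness of the scaled energy)

We have $r^2e(x,r)\to0$ as $r\to0$, uniformly in $x\in\Omega'$.
\end{lemma}

\begin{proof}
Write $\omega=\omega(r)$, $L=A(x):D^2$ and $f(y)=v(y)-v(x)-Dv(x)\cdot(y-x)-2r\omega$. On $B_{2r}(x)$ we have $-4r\omega\le f\le0$ and $|Df|\le\omega$. Let $\eta$ be a standard cutoff function between $B_r(x)$ and $B_{2r}(x)$. Then $\Lambda_u(\eta^2f)\le0$ by \eqref{eq:EL}. Moreover,
\begin{align*}
\eta\,A:D^2u&=L(\eta f)+O(\omega|D^2v|+1+\omega/r),\\
A:D^2(\eta^2f)&=\eta L(\eta f)+O(\omega|D^2v|+\omega/r),\qquad |D(\eta^2f)|\le C\omega .
\end{align*}
With $X=\|D^2v\|_{L^2(B_{2r}(x))}$ and $Y=r^{n/2}(1+\omega/r)$ we obtain, for small $r$,
\[
\int_{B_r(x)}|D^2v|^2\le C\int|L(\eta f)|^2\le C(\omega X^2+XY+Y^2)\le2^{-n}X^2+CY^2 .
\]
Thus $r^2e(x,r)\le\frac14(2r)^2e(x,2r)+C(r+\omega(r))^2$, and the claim follows by iteration.
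\end{proof}

\begin{prop}\label{prop:morrey}(Almost bounded curvature)

We have $e(x,r)\le Cr^{-1/2}$ for $x\in\Omega'$ and small $r$. Consequently $Du\in C^{0,3/4}_{loc}(\Omega)$.
\end{prop}

\begin{proof}
Let $c_1,C$ be the constants of Proposition \ref{prop:linear} for the matrices $A(x)$, $x\in\overline{\Omega'}$, and put $C_0=1+C^2|B_1|$. Fix $\tau\in(0,c_1)$ with $C_0\le\tau^{-1/2}$. We claim that there is $r_0>0$ such that
\begin{equation}\label{eq:decay}
e(x,\tau r)\le C_0\,e(x,r)\qquad\text{whenever }x\in\Omega',\ r\le r_0,\ e(x,r)\ge1/r_0 .
\end{equation}
Granting this, $e(x,\tau r)\le\max\{C_0e(x,r),\tau^{-n}/r_0\}$ for all $r\le r_0$. Iteration gives the estimate, and Morrey's lemma gives the H\"older continuity.

Suppose that \eqref{eq:decay} fails along $x_j\to x_0$ and $r_j\to0$ with $e_j=e(x_j,r_j)\to\infty$. Put $L=A(x_0):D^2$ and
\[
v_j(y)=\frac{v(x_j+r_jy)}{r_j^2\sqrt{e_j}}=\ell_j(y)+z_j(y),\qquad y\in B_1,
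\]
where $\ell_j$ is affine and $z_j$, $Dz_j$ have mean zero. Along a subsequence, $z_j\to z$ weakly in $W^{2,2}(B_1)$ and strongly in $W^{1,2}(B_1)$. By Lemma \ref{lem:cacc}, $\delta_j=r_j\sqrt{e_j}\to0$. Also $\delta_j\|z_j\|_{C^1(B_1)}\le C\omega(r_j)\to0$. Rescaling \eqref{eq:EL}, we find measures $\mu_j\ge0$ supported in $\{v_j=0\}$ with
\begin{equation}\label{eq:rescaled}
\Big|\int\phi\,d\mu_j-\int Lz_j\,L\phi\Big|\le o(1)\|D^2\phi\|_{L^2}+C\delta_j\|D\phi\|_\infty
\end{equation}
for all $\phi\in C^1_c(B_1)\cap W^{2,2}(B_1)$. In particular $\mu_j\rightharpoonup L^2z\ge0$ locally as measures.

Fix $\eta\in C_c^\infty(B_1)$, and let $J_j=\int Lz_j\,L(\eta^2z_j)$ and $J=\int Lz\,L(\eta^2z)$. The convergence of $z_j$ gives the first of the identities
\begin{equation}\label{eq:J}
J_j=J+\int\eta^2|L(z_j-z)|^2+o(1),\qquad J_j=-\int\eta^2\ell_j\,d\mu_j+o(1).
\end{equation}
The second is \eqref{eq:rescaled} with $\phi=\eta^2z_j$, since $z_j=-\ell_j$ on $\spt\mu_j$. After passing to a subsequence there are two cases.

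\emph{Case 1: $\ell_j\to\ell$.} Then $V=z+\ell\ge0$. Since $L^2V\ge0$, mollification shows that $\int LV\,L(\eta^2V)\ge0$. By \eqref{eq:J} we have $J_j\to-\int Lz\,L(\eta^2\ell)$, and therefore
\[
\int LV\,L(\eta^2V)+\int\eta^2|L(z_j-z)|^2\to0 .
\]
Both terms are nonnegative. So the first one vanishes and the second tends to zero.

\emph{Case 2: $\|\ell_j\|_{L^2(B_1)}\to\infty$.} We may assume that $\ell_j/\|\ell_j\|_{L^2}$ converges. The limit is a nonzero affine function, and it is nonnegative in $B_1$ because $v_j\ge0$. Hence it is positive in $B_1$, and $\ell_j\to+\infty$ locally uniformly. As $J_j$ is bounded, \eqref{eq:J} gives $\int\eta^2d\mu_j\to0$ and $\limsup J_j\le0$. Since $\eta$ is arbitrary, $L^2z=0$ and $J=0$. Again $\int\eta^2|L(z_j-z)|^2\to0$.

In both cases $z_j\to z$ strongly in $W^{2,2}_{loc}(B_1)$, and Proposition \ref{prop:linear} bounds $D^2z$. Hence
\[
C_0\le\lim_{j\to\infty}\frac{e(x_j,\tau r_j)}{e_j}=\frac1{|B_\tau|}\int_{B_\tau}|D^2z|^2\le C^2|B_1| ,
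\]
a contradiction.
\end{proof}

\section{The Discontinuity Set}\label{sec:sigma}

Fix $x_0\in\Omega$. In this section $B_r$ stands for $B_r(x_0)$. Choose $r_0\le r_*/8$ with $B_{2r_0}\Subset\Omega$, and $\eta\in C_c^\infty(B_{2r_0})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{r_0}$. We set
\[
\nu=\eta\mu,\qquad U=k*\nu,\qquad \mathcal K(x,y)=D^2\Phi_{A(x)}(x-y),\qquad\mathcal K_s(x,y)=(\varrho_s*D^2\Phi_{A(x)})(x-y).
\]

\begin{lemma}\label{lem:rep}(Representation of the Hessian)

There is a continuous matrix-valued function $h$ on $B_{r_0}$ such that, for every $x\in B_{r_0}$ and every $\varrho\in C_c^\infty(\R^n)$ with $\int\varrho=1$,
\[
\lim_{s\to0}\Big((\varrho_s*D^2v)(x)-\int\mathcal K_s(x,y)\,d\nu(y)\Big)=h(x).
\]
\end{lemma}

\begin{proof}
We freeze the coefficients at $x$. Let $L=A(x):D^2$ and
\[
E(x,y)=\big(A(y):D^2u(y)\big)A(y)-\big(A(x):D^2u(y)\big)A(x).
\]
Test \eqref{eq:EL} with the entries of $\phi_s=\eta\,\mathcal K_s(x,\cdot)$. In $B_{r_0}$ we have $L^2\phi_s=D^2\varrho_s(x-\cdot)$. Hence, entry by entry and for small $s$,
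\[
\int\mathcal K_s(x,y)\,d\nu(y)=(\varrho_s*D^2u)(x)+\int_{\Omega\setminus B_{r_0}}u\,L^2\phi_s\,dy+\int_\Omega E(x,\cdot):D^2\phi_s+F\cdot D\phi_s\,dy .
\]
By Lemma \ref{lem:kernel} and Proposition \ref{prop:morrey}, the contribution of a small ball $B_\tau(x)$ to the last integral is at most
\[
C\int_{B_\tau(x)}|x-y|^{\frac34-n}|D^2u|+|x-y|^{1-n}(1+|D^2u|^2)\,dy\le C\tau^{1/2},
\]
as one sees by summing over dyadic annuli. This bound is uniform in $s$ and locally uniform in $x$. Outside $B_\tau(x)$, the functions $\phi_s$ converge smoothly to $\eta\,\mathcal K(x,\cdot)$, whose derivatives depend continuously on $x$. So the last two integrals converge to a continuous function of $x$ that is independent of $\varrho$. Finally, $\varrho_s*D^2\psi\to D^2\psi$, which is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
If $x_0\notin\spt\mu$, we may choose $r_0$ so that $\nu=0$. Then $v$ is $C^2$ near $x_0$ by Lemma \ref{lem:rep}. Assume from now on that $x_0\in\spt\mu$.

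\emph{Step 1: the potential is bounded.} Let $x\in\spt\nu\cap\overline B_{r_0/2}$. Then $v(x)=0$, and $v$ is continuous. We apply Lemma \ref{lem:zero} in linear coordinates in which $A(x)=I$, and use the corresponding mollifier in Lemma \ref{lem:rep}. By \eqref{eq:ksign} and Fatou's lemma,
\[
0\le\limsup_{s\to0}A(x):(\varrho_s*D^2v)(x)\le A(x):h(x)-c\,U(x).
\]
So $U\le C$ on $\spt\nu\cap\overline B_{r_0/2}$. Lemma \ref{lem:nearest} yields $U\le C$ on $B_{r_0/4}$.

\emph{Step 2: proof of assertion 1.} Let $x\in B_{r_0/4}$. By \eqref{eq:kbound} and dominated convergence,
\begin{equation}\label{eq:Q}
\lim_{s\to0}(\varrho_s*D^2v)(x)=Q(x):=h(x)+\int\mathcal K(x,y)\,d\nu(y)
\end{equation}
for every $\varrho\in C_c^\infty$ with integral one. The function $Q$ is bounded and equals $D^2v$ almost everywhere, so $v\in C^{1,1}(B_{r_0/4})$. The rescalings $s^{-2}(v(x+sz)-v(x)-sDv(x)\cdot z)$ are then locally bounded in $C^{1,1}$. By \eqref{eq:Q} their Hessians converge to the constant $Q(x)$ as distributions. Hence the rescalings converge to $\frac12Q(x)z\cdot z$ in $C^1_{loc}$. This means that $Dv$ is differentiable at $x$ with derivative $Q(x)$. From now on $D^2v$ denotes this pointwise derivative. It is positive semidefinite on $\{v=0\}$.

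\emph{Step 3: a criterion for continuity.} Let $M(x)$ be one of the matrices in \eqref{eq:ksign}, formed with $A=A(x)$ and a fixed $\xi$. We claim that $D^2v$ is continuous at $x_0$ provided that
\begin{equation}\label{eq:crit}
\liminf_{\spt\mu\ni x\to x_0}M(x):D^2v(x)\ge M(x_0):D^2v(x_0).
\end{equation}
For small $\tau>0$ let $\nu_\tau$ be the restriction of $\nu$ to $B_\tau$, and let $U_\tau=k*\nu_\tau$. By \eqref{eq:Q}, as $x\to x_0$,
\begin{equation}\label{eq:diff}
D^2v(x)-D^2v(x_0)=\int\mathcal K(x,y)\,d\nu_\tau(y)-\int\mathcal K(x_0,y)\,d\nu_\tau(y)+o(1).
\end{equation}
Contract with $M(x)$ and use \eqref{eq:kbound}, \eqref{eq:ksign} and \eqref{eq:crit}. This gives $\limsup U_\tau(x)\le CU_\tau(x_0)$ as $x\to x_0$ within $\spt\mu$, with $C$ independent of $\tau$. Since $x_0\in\spt\nu_\tau$, Lemma \ref{lem:nearest} removes the restriction to $\spt\mu$. Now \eqref{eq:diff} shows that
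\[
\limsup_{x\to x_0}|D^2v(x)-D^2v(x_0)|\le CU_\tau(x_0).
\]
The right-hand side tends to zero with $\tau$, because $U(x_0)<\infty$. This proves the claim.

The choice $M=A$ shows that (a) implies (b), and the converse is clear. Next suppose that $\rank D^2v(x_0)\le1$. Then $D^2v(x_0)$ is a multiple of $\xi\otimes\xi$ for some $\xi\ne0$, and we choose the second matrix in \eqref{eq:ksign}. The right-hand side of \eqref{eq:crit} vanishes. The left-hand side is nonnegative, since both matrices are positive semidefinite. So $D^2v$ is continuous at $x_0$, and (a) implies (c).

\emph{Step 4: contact points of higher rank.} Let $Z$ be the set of all $x\in\Omega$ with $v(x)=0$ and $\rank D^2v(x)\ge2$. If $x\in Z$ and $v(y)=0$, then
\begin{equation}\label{eq:tangent}
0=Dv(y)=D^2v(x)(y-x)+o(|y-x|).
\end{equation}
Thus $\dist(y-x,\ker D^2v(x))=o(|y-x|)$. Fix a dense sequence $(\pi_i)$ of orthogonal projections of rank $n-2$. For each $x\in Z$ there are $i,m\in\mathbb N$ such that $|(I-\pi_i)(y-x)|\le|\pi_i(y-x)|$ for all $y\in Z\cap B_{1/m}(x)$. Divide the points belonging to a given pair $(i,m)$ into countably many sets of diameter less than $1/m$. Each of these sets lies on a Lipschitz graph over the range of $\pi_i$.

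By Step 1, $k(x-\cdot)$ is $\mu$-integrable near $x$ for every $x\in\Omega$. Hence $\mu(B_r(x))=o(r^{n-2})$ at every point. By the standard density theorem \cite[Theorem 2.56]{AFP}, $\mu$ vanishes on sets of finite $\mathcal H^{n-2}$-measure. Therefore $\mu(Z)=0$. Since $\Sigma\subset Z$, assertion 3 follows.

It also follows that $\spt\mu\setminus Z$ is dense in $\spt\mu$. So every point satisfying (c) is a limit of points at which $D^2v$ has rank at most one. Hence (c) implies (a), and assertion 2 is proved.

Finally let $n=2$. By \eqref{eq:tangent}, the points of $Z$ are isolated in $\{v=0\}$. As $\mu$ has no atoms, they do not belong to $\spt\mu$. So $\Sigma=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conf}]
Any closed embedded surface of class $C^1\cap W^{2,2}$ in $\overline O$ can be pushed into $O$ by the flow of a smooth inward pointing vector field, and then be approximated in $C^1\cap W^{2,2}$ by smooth surfaces. The energy is continuous under both operations. So $S$ is a minimizer in this larger class. At a common point, $S$ and $\partial O$ have the same tangent plane. Near that point they are graphs of functions $u\ge\psi$ over this plane, with $\psi\in C^2$. Then $u$ is a solution for the coefficients \eqref{eq:a} and $b(p)=-\kappa\sqrt{1+|p|^2}$. Near a point of $S\cap O$ the same holds with a constant $\psi<u$. Theorem \ref{thm:reg} gives $u\in C^2$.
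\end{proof}

\section{Discontinuous Curvature for the Flat Obstacle}\label{sec:counter}

We work in $\R^3$ and write points as $x=(x',t)$ and $y=(y',s)$ with $x',y'\in\R^2$. Balls are centered at the origin. \emph{Axisymmetric} means invariant under the action of $O(2)$ on $x'$. We fix a radial $\chi\in C_c^\infty(B_6)$ with $0\le\chi\le1$ and $\chi=1$ on $B_5$. The parameter $\eps>0$ is small, and \emph{all constants $C$ in this section are absolute}. Recall that $\Delta|x|=2/|x|$ and $\Delta^2|x|=-8\pi\delta_0$.

\subsection{A family of linear problems}

For $\lambda\in[-1,1]$ let $\alpha_\lambda=\sqrt{3\max\{-\lambda,0\}}$ and
\[
\sigma_\lambda(t)=\begin{cases}\frac12(t^2+\lambda)&\text{if }\alpha_\lambda\le|t|\le3,\\0&\text{otherwise.}\end{cases}
\]
This nonnegative function will be the approximate force per unit length. Its support consists of two intervals, which merge at $\lambda=0$. Define
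\[
w_\lambda(x)=\frac{t^4}{12}-\frac{|x'|^4}{32}+\frac\lambda2t^2+c_\lambda-\int_\R|x-(0,s)|\,\sigma_\lambda(s)\,ds,
\]
with $c_\lambda$ chosen such that $w_\lambda(0,2)=0$. These functions are bounded in $W^{2,2}(B_7)\cap W^{1,\infty}(B_7)$, and they depend continuously on $\lambda$ in $C^2(\overline B_7\setminus B_4)$. The polynomial part is biharmonic, so
\begin{equation}\label{eq:w}
\int\Delta w_\lambda\,\Delta\phi\,dx=8\pi\int\phi(0,s)\sigma_\lambda(s)\,ds\qquad\text{for all }\phi\in W^{2,2}_0(B_7).
\end{equation}
The even function $g_\lambda=w_\lambda(0,\cdot)$ satisfies $g_\lambda''=t^2+\lambda-2\sigma_\lambda$. Hence $g_\lambda=\frac1{12}(t^2-\alpha_\lambda^2)^2$ for $|t|\le\alpha_\lambda$, $g_\lambda=0$ on $\spt\sigma_\lambda$, and $g_\lambda\ge4(|t|-3)^2$ for $|t|\ge3$. Our boundary data are $\varphi_\lambda=|x'|^2+\eps w_\lambda$. By the Lipschitz bound, there is an absolute constant $C_0$ such that
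\begin{equation}\label{eq:phi}
\varphi_\lambda+C_0\eps^2\ge\tfrac12|x'|^2+\eps g_\lambda(t)\ge0\ \text{ in }B_7,\qquad \tfrac12|x'|^2+\eps g_\lambda(t)\ge\eps\ \text{ outside }B_4 .
\end{equation}

To accommodate the nonlinear terms later, we allow a perturbation from the set
\[
\mathcal R=\{R\in C^{2,1/2}(\overline B_7)\cap W_0^{2,2}(B_7):\ R\text{ axisymmetric},\ \|R\|_{C^{2,1/2}}\le\eps^2\}.
\]
We give $\mathcal R$ the topology of $C^2(\overline B_7)$, in which it is compact and convex. Let $v=v_{\lambda,R}$ be the minimizer of
\[
\int_{B_7}|\Delta(v-R)|^2\,dx\qquad\text{among all }v\in\varphi_\lambda+W_0^{2,2}(B_7)\text{ with }v\ge0 .
\]
By \eqref{eq:phi}, the function $\varphi_\lambda+C_0\eps^2\chi$ is admissible. So $v$ exists, and by strict convexity it is unique and axisymmetric. It is continuous by Sobolev embedding.

\begin{lemma}\label{lem:family}(Basic estimates)

For small $\eps$ the following holds for all $\lambda\in[-1,1]$ and $R\in\mathcal R$.
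\begin{enumerate}
\item $\|v-\varphi_\lambda\|_{W^{2,2}}+\|v-\varphi_\lambda\|_\infty\le C\eps^{3/2}$, and $\{v=0\}\subset B_4$.
\item There is an axisymmetric measure $\nu\ge0$, supported in $\{v=0\}$, with
\begin{equation}\label{eq:nu}
\int\Delta(v-R)\Delta\phi\,dx=8\pi\eps\int\phi\,d\nu\qquad\text{for all }\phi\in W_0^{2,2}(B_7).
\end{equation}
Its total mass is at most $C$, and its image $\bar\nu$ under $(x',t)\mapsto t$ satisfies
\begin{equation}\label{eq:nubar}
\Big|\int\phi\,d\bar\nu-\int\phi\,\sigma_\lambda\,dt\Big|\le C\sqrt\eps\,\|\phi\|_{C^2}\qquad\text{for all }\phi\in C^2([-6,6]).
\end{equation}
\item Let $N(x)=\int|x-y|\,d\nu(y)$ and $U(x)=\int|x-y|^{-1}d\nu(y)$. Then
\begin{equation}\label{eq:split}
v=|x'|^2+\eps(h-N),\qquad\|h\|_{C^{2,1/2}(\overline B_6)}\le C,\qquad\eps U\le C,\qquad\|v\|_{C^{1,1}(\overline B_6)}\le C .
\end{equation}
\item $v$ depends continuously on $(\lambda,R)$ in $W^{2,2}(B_7)$, and $\nu$ depends weakly continuously on $(\lambda,R)$.
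\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $f=v-\varphi_\lambda$ and $\phi=C_0\eps^2\chi-f$, so that $v+\phi$ is admissible. On $\{0\}\times\spt\sigma_\lambda$ we have $f=v\ge0$, and hence $\phi\le C_0\eps^2$. The variational inequality and \eqref{eq:w} give
\[
0\le\int(\Delta\varphi_\lambda+\Delta f-\Delta R)\Delta\phi\le C\eps^3+C\eps^2\|\Delta f\|_{L^2}-\|\Delta f\|_{L^2}^2 .
\]
This yields the estimate. By \eqref{eq:phi}, $v>0$ outside $B_4$.

2. The distribution $\Delta^2(v-R)$ is nonnegative and vanishes on $\{v>0\}$, which gives \eqref{eq:nu}. To get \eqref{eq:nubar}, insert $\chi(x)\phi(t)$ into \eqref{eq:nu} and \eqref{eq:w} and use assertion 1. The choice $\phi=1$ bounds the mass.

3. Define $h$ by \eqref{eq:split}. Then $h-R/\eps$ is biharmonic in $B_7$ and bounded by $C$. Interior estimates give the bound for $h$. If $v(x)=0$, then $v(x+z)+v(x-z)-2v(x)\ge0$, so
\[
\eps\big(N(x+z)+N(x-z)-2N(x)\big)\le C|z|^2 .
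\]
Sum over the three coordinate directions, divide by $|z|^2$ and let $|z|\to0$. The second differences of $|\cdot|$ are nonnegative, so Fatou's lemma gives $\eps U(x)\le C$. By Lemma \ref{lem:nearest}, which is scale invariant for $n=3$, we have $\eps U\le C$ everywhere. The elementary inequality $\big|\frac p{|p|}-\frac q{|q|}\big|\le\frac{2|p-q|}{|q|}$ implies
\begin{equation}\label{eq:DW}
|DN(x)-DN(\tilde x)|\le2\,|x-\tilde x|\,U(\tilde x),
\end{equation}
and the $C^{1,1}$ bound follows.

4. Let $v_1,v_2$ belong to $(\lambda_1,R_1)$ and $(\lambda_2,R_2)$. Put $f=(1-\chi)(\varphi_{\lambda_1}-\varphi_{\lambda_2})$ and $\phi=v_1-v_2-f\in W_0^{2,2}(B_7)$. By \eqref{eq:nu},
\[
\int\Delta(\phi+f-R_1+R_2)\Delta\phi=-8\pi\eps\Big(\int v_2\,d\nu_1+\int v_1\,d\nu_2\Big)\le0 .
\]
So $\|v_1-v_2\|_{W^{2,2}}\le C\|f\|_{W^{2,2}}+C\|R_1-R_2\|_{W^{2,2}}$. The continuity of $\nu$ follows from \eqref{eq:nu}.
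\end{proof}

Note that $v-R$ is a solution for $\mathcal P$ in $B_6$ with obstacle $-R$. By Theorem \ref{thm:reg}, $v$ is twice differentiable at every point of $B_6$.

\subsection{Reduction to one dimension}

Let $S\subset(-4,4)$ be the projection of $\{v=0\}$ to the $t$-axis. It is compact and contains $\spt\bar\nu$. We measure the size of the force near a height $t$ by
\[
\theta(t)=\sup_{r>0}r^{-3/2}\,\bar\nu\big((t-r,t+r)\big)\in[0,\infty].
\]

\begin{lemma}\label{lem:thin}(Points of weak force)

There is an absolute constant $C_1$ with the following property. Let $M\ge1$, and let $\eps$ be small depending only on $M$. Suppose that $|t_0|\le\frac52$ and $\theta(t_0)\le M$. Then:
\begin{enumerate}
\item $\rank D^2v(0,t_0)\ge2$.
\item Every zero $(x',t)$ of $v$ satisfies $|x'|\le CM\eps\,|t-t_0|^{3/2}$.
\item There are $\beta\in\R$ and a continuous function $G$ with $G''=\beta-2\bar\nu$ such that
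\begin{equation}\label{eq:G}
G(t)\ge-C_1|t-t_0|^{5/2}\ \text{ for }|t|\le6,\qquad G(t)\le C_1|t-t_0|^{5/2}\ \text{ for }t\in S .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=|s-t_0|$ for $y=(y',s)$, and $r=|t-t_0|$. The plane $\{q=0\}$ is a $\nu$-null set. Summing over dyadic intervals, we find
\begin{equation}\label{eq:dyadic}
\int\frac{d\nu}{q}\le CM,\qquad\int_{\{q<2r\}}\frac{d\nu}q\le CMr^{1/2},\qquad\int_{\{q\ge2r\}}\frac{d\nu}{q^2}\le CMr^{-1/2}.
\end{equation}

1. We have $U(0,t_0)\le CM$. By \eqref{eq:split} and \eqref{eq:DW}, $D^2v(0,t_0)=\operatorname{diag}(2,2,0)+O(M\eps)$.

2. Split $N=N_1+N_2$, where $N_1$ is the potential of the part of $\nu$ in $\{q<2r\}$. Then $|DN_1|\le M(2r)^{3/2}$. If $q\ge2r$, then $|y-(0,t)|\ge q/2$. So \eqref{eq:DW}, applied to $N_2$, gives $|DN_2(x',t)-DN_2(0,t)|\le CM|x'|$. By symmetry, $D_{x'}N_2$ and $D_{x'}h$ vanish on the axis. Since $D_{x'}v(x',t)=0$, we obtain
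\[
2|x'|\le CM\eps\,|x'|+CM\eps\,r^{3/2}.
\]
For small $\eps$ the first term on the right can be absorbed.

3. Let $\gamma_y(t)=\sqrt{(t-s)^2+|y'|^2}-|t-s|$. Then
\[
\frac{v(0,t)}\eps=h(0,t)-\int\gamma_y(t)\,d\nu(y)-\int|t-s|\,d\bar\nu(s).
\]
By scaling, $0\le\gamma_y\le|y'|$ and $|\gamma_y^{(m)}(t)|\le C|y'|\,|t-s|^{-m}$ for $t\ne s$ and $m\le3$. By assertion 2, $|y'|\le CM\eps\,q$ on $\spt\nu$. Let $T_y$ be the Taylor polynomial of degree two of $\gamma_y$ at $t_0$. Its coefficients are $\nu$-integrable by \eqref{eq:dyadic}. If $q<2r$, we estimate $\gamma_y$ and $T_y$ separately and get $|\gamma_y(t)-T_y(t)|\le CM\eps\,r^2/q$. If $q\ge2r$, Taylor's theorem gives $|\gamma_y(t)-T_y(t)|\le CM\eps\,r^3/q^2$. Hence
\[
\int|\gamma_y(t)-T_y(t)|\,d\nu(y)\le CM^2\eps\,r^{5/2}.
\]
Let $T$ be the Taylor polynomial of degree two of $h(0,\cdot)$ at $t_0$, and put
\[
G(t)=T(t)-\int T_y(t)\,d\nu(y)-\int|t-s|\,d\bar\nu(s).
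\]
Then $G''=\beta-2\bar\nu$ for a constant $\beta$. If $M^2\eps\le1$, then $|G(t)-v(0,t)/\eps|\le Cr^{5/2}$ for $|t|\le6$. The first inequality in \eqref{eq:G} follows from $v\ge0$. If $t\in S$ and $v(x',t)=0$, then the $C^{1,1}$ bound and assertion 2 give $v(0,t)\le C|x'|^2\le CM^2\eps^2r^3\le C\eps\,r^{5/2}$. This proves the second inequality.
\end{proof}

The constant $C_1$ does not depend on $M$. As a result, a bound for $\theta$ improves itself at certain points.

\begin{lemma}\label{lem:improve}(Improvement of the bound)

There is an absolute constant $K\ge1$ with $\bar\nu(\R)\le K$ such that the following holds. In the situation of Lemma \ref{lem:thin}, assume that either
\begin{enumerate}
\item[(i)] $t_0$ is the midpoint of a bounded component of $\R\setminus S$, or
\item[(ii)] $t_0\in S\setminus\spt\bar\nu$.
\end{enumerate}
Then $\theta(t_0)\le K/2$.
\end{lemma}

\begin{proof}
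We first show that
\begin{equation}\label{eq:mass}
\bar\nu([t_0-r,t_0+r])\le C\big(\max\{\beta,0\}\,r+r^{3/2}\big)\qquad\text{for }0<r\le1 .
\end{equation}
We may assume that $\spt\bar\nu$ meets this interval. Let $t_1\le t_2$ be the smallest and the largest point of the intersection. Since $G-\frac\beta2t^2$ is concave,
\[
G(t_2+r)\le G(t_2)+G'(t_2+)\,r+\tfrac\beta2r^2 .
\]
By \eqref{eq:G} this gives $G'(t_2+)\ge-Cr^{3/2}-\frac\beta2r$. In the same way $G'(t_1-)\le Cr^{3/2}+\frac\beta2r$. Now \eqref{eq:mass} follows from
\[
2\bar\nu([t_1,t_2])=\beta(t_2-t_1)+G'(t_1-)-G'(t_2+).
\]

Let $d=\dist(t_0,\spt\bar\nu)$. It is positive in both cases, and finite by \eqref{eq:nubar}. On $[t_0-d,t_0+d]$, $G$ is a polynomial with second derivative $\beta$. We claim that $\beta\le2C_1\sqrt d$. In case (i) the component is $(t_0-l,t_0+l)$ with $l\le d$. Then \eqref{eq:G} gives
\[
\beta l^2=G(t_0+l)+G(t_0-l)-2G(t_0)\le2C_1l^{5/2}.
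\]
In case (ii), \eqref{eq:G} forces $G(t_0)=0$ and then $G'(t_0)=0$. One of the points $t_0\pm d$ belongs to $S$, so $\frac\beta2d^2\le C_1d^{5/2}$. This proves the claim.

Now $\bar\nu((t_0-r,t_0+r))$ vanishes for $r\le d$. It is at most $Cr^{3/2}$ for $d<r\le1$ by \eqref{eq:mass}, and at most $\bar\nu(\R)\le C$ for $r\ge1$. So $\theta(t_0)\le C$, and we choose $K$ accordingly.
\end{proof}

\subsection{The critical parameter}

\begin{prop}\label{prop:critical}(Every family contains a singular solution)

If $\eps$ is smaller than an absolute constant, the following holds. For every continuous path $[-1,1]\ni\lambda\mapsto R_\lambda\in\mathcal R$ there are $\lambda^*$ and $x^*\in B_2$ such that $v=v_{\lambda^*,R_{\lambda^*}}$ and its measure $\nu$ satisfy
\[
x^*\in\spt\nu,\qquad\rank D^2v(x^*)\ge2 .
\]
\end{prop}

\begin{proof}
We write $v_\lambda,\bar\nu_\lambda,S_\lambda,\theta_\lambda$ for the objects belonging to $(\lambda,R_\lambda)$. We take $\eps$ so small that Lemmas \ref{lem:thin} and \ref{lem:improve} apply with $M=3K$.

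By weak continuity of $\bar\nu_\lambda$, the function $(t,\lambda)\mapsto\theta_\lambda(t)$ is lower semicontinuous. Moreover, for $(t_j,\lambda_j)\to(t,\lambda)$ with $|t|<3$,
\begin{equation}\label{eq:usc}
\inf_j\dist(t_j,\spt\bar\nu_{\lambda_j})>0\quad\Longrightarrow\quad\limsup_{j\to\infty}\theta_{\lambda_j}(t_j)\le\theta_\lambda(t).
\end{equation}
Indeed, in this case only radii in a compact subset of $(0,\infty)$ matter. If $r_j\to r>0$, then
\[
\limsup_{j\to\infty}\bar\nu_{\lambda_j}((t_j-r_j,t_j+r_j))\le\bar\nu_\lambda([t-r,t+r])\le\theta_\lambda(t)\,r^{3/2}.
\]
We consider the compact set
\[
\mathcal G=\big\{(t,\lambda)\in[-\tfrac52,\tfrac52]\times[-1,1]:\ \theta_\lambda(t)\le K\big\}.
\]

\emph{Step 1: $\mathcal G$ is nonempty and contained in $(-2,2)\times[-1,1)$.} We have $g_{-1}\ge\frac13$ on $[-1,1]$. By \eqref{eq:phi} and Lemma \ref{lem:family}, $S_{-1}$ does not meet $[-1,1]$. Hence $\theta_{-1}(0)\le\bar\nu_{-1}(\R)\le K$, that is, $(0,-1)\in\mathcal G$.

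Now let $|t|\le\frac52$, and assume that $|t|\ge2$ or $\lambda=1$. Then $\sigma_\lambda\ge\frac12$ on $(t-\frac14,t+\frac14)$. Fix $r=(5K)^{-2}$. We use \eqref{eq:nubar} with a cutoff function between $(t-\frac r2,t+\frac r2)$ and $(t-r,t+r)$. For small $\eps$ this gives
\[
\bar\nu_\lambda((t-r,t+r))\ge r/4>Kr^{3/2}.
\]
So $(t,\lambda)\notin\mathcal G$. The choice $t=\pm\frac94$ also shows that $S_\lambda$ meets both $(-\frac52,-2)$ and $(2,\frac52)$.

Let $\lambda^*<1$ be the largest value of $\lambda$ attained on $\mathcal G$. Let $t^*\in(-2,2)$ be the largest $t$ with $(t,\lambda^*)\in\mathcal G$.

\emph{Step 2: $t^*\in S_{\lambda^*}$.} Suppose not. By Step 1, $t^*$ then lies in a component $(t_0-l,t_0+l)\subset(-\frac52,\frac52)$ of $\R\setminus S_{\lambda^*}$. The interval $(t_0-r,t_0+r)$ carries no mass if $r\le l$, and it is contained in $(t^*-2r,t^*+2r)$ if $r>l$. Hence $\theta_{\lambda^*}(t_0)\le2^{3/2}K\le M$. Lemma \ref{lem:improve}(i) improves this to $\theta_{\lambda^*}(t_0)\le K/2$.

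Since $v_\lambda\to v_{\lambda^*}$ uniformly as $\lambda\to\lambda^*$, the sets $S_\lambda$ avoid $[t_0-\frac l2,t_0+\frac l2]$ for $\lambda$ near $\lambda^*$. By \eqref{eq:usc}, $(t_0,\lambda)\in\mathcal G$ for some $\lambda>\lambda^*$. This contradicts the choice of $\lambda^*$.

\emph{Step 3: $t^*\in\spt\bar\nu_{\lambda^*}$.} Otherwise Step 2 and Lemma \ref{lem:improve}(ii) give $\theta_{\lambda^*}(t^*)\le K/2$. By \eqref{eq:usc}, $(t,\lambda^*)\in\mathcal G$ for some $t>t^*$. This contradicts the choice of $t^*$.

Thus the compact set $\spt\nu$ contains a point of the form $(x',t^*)$. By Lemma \ref{lem:thin}, $x'=0$, and $D^2v$ has rank at least two at this point.
\end{proof}

\subsection{The bending energy}

From now on $\eps$ is fixed as in Proposition \ref{prop:critical}, and $a$ is given by \eqref{eq:a}. Note that $a(0)=I$ and $Da(0)=0$. For small $\delta>0$ we consider
\[
\mathcal F(v)=\int_{B_7}\big(a(\delta\chi Dv):D^2v\big)^2dx .
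\]
On $B_5$ the integrand is that of $\delta^{-2}\mathcal W(\delta v)$, and outside $B_6$ it is $(\Delta v)^2$. Write $\tilde A=a(\delta\chi Dv)$ and $\tilde A_i=\delta\chi\,\partial_ia(\delta\chi Dv)$. Half of the first variation of $\mathcal F$ is
\begin{equation}\label{eq:varF}
\int\Delta v\,\Delta\phi+E:D^2\phi+F\cdot D\phi\,dx,
\end{equation}
where now $E=(\tilde A:D^2v)\tilde A-(\Delta v)I$ and $F_i=(\tilde A:D^2v)(\tilde A_i:D^2v)$. Although $D^2v$ may be discontinuous, these two terms are H\"older continuous.

\begin{lemma}\label{lem:holder}(The nonlinear terms)

For $v=v_{\lambda,R}$, the functions $E$ and $F$ vanish outside $\spt\chi$, and $\|E\|_{C^{0,1/2}}+\|F\|_{C^{0,1/2}}\le C\delta$.
\end{lemma}

\begin{proof}
Each component of $E$ and $F$ is a sum of products $mP$. Here $m$ is an entry of $\tilde A-I$ or of some $\tilde A_i$, and $P$ is a polynomial in the entries of $\tilde A$ and $D^2v$. By \eqref{eq:split}, $|P|\le C$ on $\overline B_6$, and $m$ is Lipschitz with constant $C\delta$. The function $m$ vanishes outside $\spt\chi$. It also vanishes on $\spt\nu$, because $Dv=0$ there. So $|m|\le C\delta\,d$, where $d=\dist(\cdot,\spt\nu)$.

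Let $x,y\in\overline B_6$. If $|x-y|\ge d(x)/2$, then $|mP|(x)+|mP|(y)\le C\delta|x-y|$. If $|x-y|<d(x)/2$, we use that $\eps|D^3N|\le C\eps U/d\le C/d$. This gives
\[
|P(x)-P(y)|\le C|x-y|^{1/2}+C\frac{|x-y|}{d(x)},
\]
and hence $|(mP)(x)-(mP)(y)|\le C\delta|x-y|^{1/2}$.
\end{proof}

\begin{prop}\label{prop:fixed}(A continuous family of nonlinear solutions)

There is an absolute constant $c_0>0$ such that for small $\delta$ there is a continuous path $\lambda\mapsto R_\lambda\in\mathcal R$ with the following properties. For $v=v_{\lambda,R_\lambda}$ and $\phi\in W_0^{2,2}(B_7)$, the expression \eqref{eq:varF} equals $8\pi\eps\int\phi\,d\nu$. If in addition $v+\phi\ge0$ and $\delta\|\chi D\phi\|_\infty\le c_0$, then
\begin{equation}\label{eq:Fmin}
\mathcal F(v+\phi)\ge\mathcal F(v)+\tfrac14\|\Delta\phi\|_{L^2}^2 .
\end{equation}
\end{prop}

\begin{proof}
Given $(\lambda,R)$, form $E$ and $F$ with $v=v_{\lambda,R}$. Define $T=T_\lambda(R)\in W_0^{2,2}(B_7)$ by
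\[
\int\Delta T\,\Delta\phi=-\int E:D^2\phi+F\cdot D\phi\qquad\text{for all }\phi\in W_0^{2,2}(B_7).
\]
This function is axisymmetric. It is the sum of $\Phi*(\operatorname{div}F-\operatorname{div}\operatorname{div}E)$ and a biharmonic function with smooth boundary data. By the Schauder estimates for singular integrals and Lemma \ref{lem:holder}, $\|T\|_{C^{2,1/2}}\le C\delta$. So $T\in\mathcal R$ if $C\delta\le\eps^2$.

By assertions 3 and 4 of Lemma \ref{lem:family}, $E$ and $F$ depend continuously on $(\lambda,R)$ in $L^2$. Hence $T_\lambda(R)$ is continuous with values in $W^{2,2}$ and, by compactness of $\mathcal R$, with values in $C^2$. Schauder's fixed point theorem gives a fixed point $R$ of $T_\lambda$. For a fixed point, \eqref{eq:varF} equals $\int\Delta(v-R)\Delta\phi=8\pi\eps\int\phi\,d\nu$.

We prove \eqref{eq:Fmin} for an arbitrary fixed point. Put $W=\tilde A:D^2v$ and
\[
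Z=a\big(\delta\chi D(v+\phi)\big):D^2(v+\phi)-W,\qquad Z_1=\tilde A:D^2\phi+\sum_i\partial_i\phi\,\tilde A_i:D^2v .
\]
By Taylor's theorem and \eqref{eq:split},
\[
|Z-\Delta\phi|\le C(c_0+\delta)\big(|D^2\phi|+|D\phi|\big),\qquad|W|\,|Z-Z_1|\le C\delta\,|D\phi|\big(|D^2\phi|+|D\phi|\big).
\]
Moreover $\int WZ_1=8\pi\eps\int\phi\,d\nu\ge0$, since $\phi\ge0$ on $\{v=0\}$. For small $c_0$ and $\delta$, Poincar\'e's inequality now gives
\[
\mathcal F(v+\phi)-\mathcal F(v)=\int Z^2+2WZ_1+2W(Z-Z_1)\ge\tfrac14\|\Delta\phi\|_{L^2}^2 .
\]

Let $v_1,v_2$ come from two fixed points of $T_\lambda$. Then $\delta\|\chi D(v_1-v_2)\|_\infty\le C\delta\le c_0$. Applying \eqref{eq:Fmin} in both directions gives $v_1=v_2$. Since $T_\lambda(R)$ depends only on $v_{\lambda,R}$, the fixed point $R_\lambda$ is unique. Its continuity in $\lambda$ follows from uniqueness, the compactness of $\mathcal R$ and the joint continuity of $T$.
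\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n=3$ and $B=B_5$. For $\mathcal P$, apply Proposition \ref{prop:critical} to the path $R_\lambda=0$ and put $u=v$. For $\mathcal W$, apply it to the path of Proposition \ref{prop:fixed} and put $u=\delta v$. In both cases $u$ is a solution in $B$ with $\psi=0$, its zero set lies in $B_4$, and its contact force is a positive multiple of $\nu$. By Theorem \ref{thm:reg}, $x^*\in\Sigma$. Inequality \eqref{eq:strict} follows from \eqref{eq:nu} for $\mathcal P$ and from \eqref{eq:Fmin} for $\mathcal W$.

For $n>3$ we regard $u$ as a function on $B_5\times\R^{n-3}$. In $\Lambda_u(\phi)$, the terms containing a derivative of $\phi$ in one of the new variables integrate to zero. So \eqref{eq:EL} holds with the product of the contact force and Lebesgue measure, and $\{x^*\}\times\R^{n-3}\subset\Sigma$.
\end{proof}

\begin{remark}
For the plate energy and $n=4$ there is also an explicit example. For $x=(x',t)\in B_{1/2}\subset\R^3\times\R$ let $\rho=|x'|$ and $s=\sqrt{(\rho-1)^2+t^2}$. Put
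\[
u=\frac{s^2-1-(s^2+1)\log s}{\rho}\ \text{ if }s<1,\qquad u=0\ \text{ if }s\ge1 .
\]
The numerator is positive for $s<1$ and vanishes to third order at $s=1$. Since $1-s\le\rho$, we have $u\in C^{1,1}$. From $\Delta(f/\rho)=(f_{\rho\rho}+f_{tt})/\rho$ we get $\Delta u=-4\rho^{-1}\log s$ on $\{s<1\}$. So $\Delta u$ is bounded, nonnegative, continuous away from the origin, and harmonic where $u>0$. Hence $\Delta^2u\ge0$, and $u$ is a solution with $\psi=0$. At the origin, $\Delta u$ has the limit $4$ along $\{t=0\}$ and the limit $0$ along the axis.
\end{remark}

\section{Sharpness}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, assertion 1]
As before it suffices to treat $n=3$. Let $v^\eps$ be the function $v_{1,0}$ of Section \ref{sec:counter} with parameter $\eps$, and put $V_\eps=\chi\,(v^\eps-|x'|^2)$. Then $|x'|^2+V_\eps\ge0$ and $\|V_\eps\|_{C^{1,1}}\le C$. In $B_7\setminus\overline B_4$ the function $v^\eps-|x'|^2$ is biharmonic and of size $O(\eps)$. Hence
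\[
\Delta^2V_\eps=\mu_\eps+f_\eps,\qquad f_\eps\in C_c^\infty(B_6),\qquad\|f_\eps\|_{C^m}\le C_m\eps\quad(m\in\mathbb N).
\]
Here $\mu_\eps\ge0$ is a nonzero measure of mass at most $C\eps$, supported in $B_4\cap\{|x'|^2+V_\eps=0\}$.

Let $\mathcal C\subset[0,1]$ be a Cantor set of positive length, with bounded complementary intervals $(t_j-7r_j,t_j+7r_j)$. Put $x_j=(0,t_j)$ and
\[
v(x)=|x'|^2+\sum_jr_j^2\,V_{\eps_j}\Big(\frac{x-x_j}{r_j}\Big),\qquad f(x)=\sum_jr_j^{-2}f_{\eps_j}\Big(\frac{x-x_j}{r_j}\Big).
\]
We let $\eps_j$ tend to zero so fast that $f\in C_c^\infty(\R^3)$. The summands have disjoint supports. Therefore $v\ge0$, $v\in C^{1,1}_{loc}$, and $\Delta^2v=\mu+f$, where $\mu\ge0$ is supported in $\{v=0\}$ and charges each ball $B_{4r_j}(x_j)$. So $u=v+\psi$ is a solution for the smooth obstacle $\psi=-\Phi*f$.

Let $t\in\mathcal C$. Every neighborhood of $(0,t)$ contains one of these balls, so $(0,t)\in\spt\mu$. Moreover $v(x',t)=|x'|^2$ for all $x'$, so $\rank D^2v(0,t)\ge2$. By Theorem \ref{thm:reg}, $\{0\}\times\mathcal C\subset\Sigma$.
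\end{proof}

For the plate, the absence of an a priori modulus of continuity was already observed in \cite{CF}. The following construction gives a single solution that violates a prescribed modulus, and it applies to both energies.

\begin{proof}[Proof of Theorem \ref{thm:sharp}, assertion 2]
Start with a small $\delta_1>0$ and $r_0=1$. Choose inductively $0<r_j<r_{j-1}/4$ with $\omega(\sqrt{r_j})\le\delta_j/j$, and set $\delta_{j+1}=\min\{\delta_j/2,r_j^j\}$. Let
\[
m_j=\frac{\delta_j}{\log(1/r_j)},\qquad m(r)=\sum_{j\ge1:\ r_j<r}m_j,\qquad J(r)=\int_0^r\frac{m(s)}s\,ds .
\]
Then $J(1)\le2\delta_1$, $J(r_j)\le2r_j^j$ and $J(\sqrt{r_j})\ge\delta_j/2$.

For a radial function $u=u(r)$ put $y=u'/\sqrt{1+u'^2}$, $g=(1-y^2)^{-1/2}$ and $h=gH$. Then $H=(ry)'/r$ and $\mathcal W(u)=2\pi\int H^2g\,r\,dr$. A radial variation $\phi$ changes $y$ at the rate $g^{-3}\phi'$. If $h$ is absolutely continuous, an integration by parts gives
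\begin{equation}\label{eq:radial}
\Lambda_u(\phi)=-2\pi\int_0^1r\,g^{-3}\big(h'-\tfrac12h^2yg\big)\,\phi'\,dr .
\end{equation}
We therefore solve
\[
y(r)=\frac1r\int_0^r\frac{sh}g\,ds,\qquad h(r)=\int_0^r\Big(\frac12h^2yg+g^3\,\frac ms\Big)ds .
\]
For small $\delta_1$, the right-hand sides define a contraction on the set of continuous pairs $(y,h):[0,1]\to[0,4\delta_1]^2$. For the fixed point, $h$ is nondecreasing, $J\le h\le2J$, $y\le rh/2$ and $1\le g\le2$. In particular $y'=h/g-y/r\ge0$. So $u(r)=\int_0^ryg\,ds$ is nonnegative and convex, and it defines a radial function in $C^2(B_1)$.

By \eqref{eq:radial}, $\Lambda_u(\phi)=2\pi\sum_jm_j\phi(r_j)$ for radial $\phi$. The distribution $\Lambda_u$ is rotation invariant. Hence it is a nonnegative measure concentrated on the circles $\{|x|=r_j\}$.

Let $\ell_j$ be the tangent line of $r\mapsto u(r)$ at $r_j$. Choose $\zeta\in C_c^\infty((\frac12,2))$ with $0\le\zeta\le1=\zeta(1)$, and put
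\[
\psi(x)=\sum_{j\ge1}\zeta(|x|/r_j)\,\ell_j(|x|).
\]
The summands have disjoint supports, and $u(r_j)+u'(r_j)\le Cr_j^j$. So $\psi\in C^\infty(B_1)$. We have $\psi\le u$, with equality on the circles and at the origin. Thus $u$ is a solution. Finally, $H(0)=0$, while
\[
H(\sqrt{r_j})\ge\tfrac12J(\sqrt{r_j})\ge\tfrac j4\,\omega(\sqrt{r_j}).
\]
For $\mathcal P$ the same argument applies with $y=u'$, $g=1$ and $h=\Delta u=J$.
\end{proof}

\begin{remark}
The obstacles in Theorem \ref{thm:sharp} are only required to be smooth. For $\psi=0$ we leave open whether $D^2u$ is H\"older continuous when $n=2$, and whether $\Sigma$ has dimension at most $n-3$ when $n\ge3$.
\end{remark}

\appendix
\section{Proofs of Results in Section \ref{sec:prelim}}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Write $\hat z=z/|z|$. With a constant $c_n>0$ we have
\[
D^2\Phi(z)=-c_n|z|^{2-n}\big(I-(n-2)\,\hat z\otimes\hat z\big)\qquad\text{if }n\ge3,
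\]
and $8\pi D^2\Phi(z)=(2\log|z|+1)I+2\,\hat z\otimes\hat z$ if $n=2$. This gives \eqref{eq:kbound}.

The two matrices in \eqref{eq:ksign} are $M=A^{1/2}PA^{1/2}$, with $P=I$ or $P=I-e\otimes e$, where $e=A^{1/2}\xi/|A^{1/2}\xi|$. Moreover,
\[
M:D^2\Phi_A(z)=(\det A)^{-1/2}\,P:D^2\Phi(A^{-1/2}z).
\]
For $n\ge3$ we have $P:(I-(n-2)\,\hat z\otimes\hat z)\ge(n-1)-(n-2)=1$. For $n=2$ the logarithm dominates when $|z|$ is small. This proves \eqref{eq:ksign}.

For the mollified kernel, let $\spt\varrho\subset B_l$. If $|z|\ge2ls$, we average the bounds \eqref{eq:kbound}. If $|z|<2ls$, we use the local integrability of $D^2\Phi_A$ and $D^3\Phi_A$ and let all further derivatives fall on $\varrho_s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nearest}]
For $y\in\spt\nu$ we have $|\bar x-y|\le|\bar x-x|+|x-y|\le2|x-y|$. If $n\ge3$, this gives $k(x-y)\le2^{n-2}k(\bar x-y)$. If $n=2$, it gives $k(x-y)\le\log2+k(\bar x-y)\le2k(\bar x-y)$.
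\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
An integration by parts shows that
\[
\frac d{ds}(\tilde\varrho_s*V)(x)=-\int D\varrho(z)\cdot DV(x+sz)\,dz=s\,(\varrho_s*\Delta V)(x).
\]
If the claim were false, $s\mapsto(\tilde\varrho_s*V)(x)$ would be strictly decreasing for small $s>0$, with limit $0$ at $s=0$. This is impossible for a nonnegative function.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
After a linear change of variables and a rescaling, we may assume that $L=\Delta$ and $\|D^2V\|_{L^2(B_1)}\le1$. Let $\mu=\Delta^2V$ and $r=r_*/4$, and let $\nu$ be the restriction of $\mu$ to $B_r$. Testing with a cutoff function shows that $\nu$ has mass at most $C$. The function $h=V-\Phi*\nu$ is biharmonic in $B_r$, and $\|D^2h\|_{L^1(B_r)}\le C$. Hence $|D^2h|\le C$ in $B_{r/2}$. By \eqref{eq:kbound} it remains to bound $U=k*\nu$ in $B_{r/16}$. This is immediate if $\spt\nu$ does not meet $B_{r/8}$.

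Otherwise the second alternative of the hypothesis holds, and
\[
\int\eta^2(\tilde\varrho_s*V)\,d\mu=\int\Delta V\,\Delta\big(\eta^2(\tilde\varrho_s*V)\big)\,dx\to0\qquad(s\to0).
\]
By Fatou's lemma, Lemma \ref{lem:zero} applies at $\mu$-almost every point $x$. If such a point lies in $B_{r/2}$, then \eqref{eq:ksign} and Fatou's lemma give $0\le\Delta h(x)-c\,U(x)$. Since $U$ is lower semicontinuous, $U\le C$ on all of $\spt\nu\cap B_{r/2}$. Every point of $B_{r/8}$ has its nearest points of $\spt\nu$ in $B_{r/2}$. So Lemma \ref{lem:nearest} gives $U\le C$ in $B_{r/8}$.
\end{proof}

\end{document}
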